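# Cohomology theories with stable envelopes

Claude

*Autonomous unpublished manuscript*

**Abstract.** Stable envelopes are known in equivariant cohomology, K-theory and elliptic cohomology. We prove that this list cannot be continued. Starting from a formal group law, we classify the classes on $T^*\mathbb P^{n-1}$, $n\ge4$, that have the support, normalization and wall-crossing of stable envelopes. They correspond bijectively to marked Weierstrass cubics with the given formal group. In particular, there are no stable envelopes in complex cobordism or in Morava theories of height at least 3. At heights 1 and 2 they exist in general, and they lift to topological modular forms.

## 1 Introduction

### 1.1 Beyond elliptic cohomology

**1.1.1.** Stable envelopes extend the attracting manifolds of a torus action to canonical equivariant classes. Their wall-crossing produces rational, trigonometric and elliptic R-matrices [MO, AO]. Okounkov [O] proved that elliptic stable envelopes exist in great generality, by an induction based on the vanishing of cohomology on abelian varieties.

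**1.1.2.** All known constructions use a degree condition, which makes sense because the group of the theory lies on a cubic curve. A general complex oriented theory has only a formal group. Hall algebras of quivers exist for every formal group [YZ], so one may hope that some other condition, with other parameters, produces stable envelopes in every theory, and universally in complex cobordism.

**1.1.3.** We show that this is impossible. We discard the degree condition, assume nothing about Kähler parameters, and keep only the three properties in Definition 1. The results are as follows.

* On $T^*\mathbb P^{n-1}$, $n\ge4$, these properties force the formal group to be that of a cubic curve. They also produce the Kähler parameter and its dynamical shift, and they determine the classes up to units (Theorem 1).
* In the generality of [O], elliptic stable envelopes lift to equivariant TMF, uniquely up to a contractible choice (Theorem 2).
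* A formal group of finite height admits stable envelopes, after a field extension, if and only if its height is at most 2 (Theorem 3).

**1.1.4.** The classification is proved for $T^*\mathbb P^{n-1}$ only. This suffices to rule out a general theory. For other varieties we prove existence, but not that Definition 1 has no further solutions.

### 1.2 Assumptions

**1.2.1.** Let $\Bbbk$ be an integral domain with a formal group law $\mathsf F$, whose sum and difference we write as $\oplus$ and $\ominus$. Any auxiliary parameters are regarded as elements of $\Bbbk$. The sign $\doteq$ means equality up to a unit.

**1.2.2.** Let $X$ be a symplectic resolution with an action of $T=A\times\mathbb C^\times_\hbar$, where $\hbar$ is the character of the symplectic form. We assume that $X^A$ is finite and that some cocharacter of $T$ contracts the affinization of $X$. Then $X$ is paved by affine cells. We write $h_T(X)$ for the completed base change of $MU_T^*(X)$ to $\Bbbk$. Euler classes are denoted by $e$, and $e(\hbar)$ is abbreviated to $\hbar$.

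**1.2.3.** The tangent weights at fixed points divide $\operatorname{Lie}_{\mathbb R}A$ into chambers. A chamber $\mathfrak C$ defines attracting manifolds $\operatorname{Attr}(p)$, repelling directions $N_{<0}$, and the partial order generated by $q\le p$ for $q\in\overline{\operatorname{Attr}(p)}$.

### 1.3 The axioms

**Definition 1.** *Stable envelopes* for $X$ over $\Bbbk$ are classes $\operatorname{Stab}_{\mathfrak C}(p)\in h_T(X)$, one for each chamber and fixed point, with the following properties.

* **Support.** $\operatorname{Stab}_{\mathfrak C}(p)|_q=0$ unless $q\le p$.
* **Normalization.** $\operatorname{Stab}_{\mathfrak C}(p)|_p\doteq e(N_{<0})$, and the restrictions to the other fixed points vanish at $\hbar=0$.
* **Locality.** Let $\mathfrak C_+,\mathfrak C_-$ be adjacent along the wall of a primitive character $\alpha$. After rescaling each class by a unit of $h_T(\mathrm{pt})$,
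$$\operatorname{Stab}_{\mathfrak C_-}(p)=\sum_qR_{qp}\operatorname{Stab}_{\mathfrak C_+}(q),\qquad R_{qp}\in\operatorname{Frac}\Bbbk[[e(\alpha),\hbar]],$$
where $q$ runs over the fixed points in the component of $X^{\ker\alpha}$ through $p$.

Locality is a weak form of the triangle lemma of [MO, AO]. The matrix $R$ may depend on the pair of chambers in any way, so all dynamical shifts are allowed.

Two systems are *equivalent* if they differ by one common unit of $h_T(X)$ and by individual units of $h_T(\mathrm{pt})$. In elliptic cohomology, this is the freedom of trivializing line bundles.

### 1.4 Earlier work

Bressler and Evens [BE] showed that braid relations for Demazure operators single out cohomology and K-theory. Over $\mathbb C$, Etingof and Varchenko [EV] classified dynamical R-matrices of $\mathfrak{gl}_N$ type, with the form of the dynamical shift given in advance. Polishchuk [P] and Matthes [M] characterized the Kronecker function by the Fay identity, and a related addition theorem characterizes the Krichever genus, see [BB].

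Theorem 1 is in the spirit of these results. However, all formal groups are isomorphic in characteristic zero, so arguments with logarithms and differential equations cannot see the height. Our proof recovers the chord construction on a plane cubic directly. The proof of Theorem 2 adapts the vanishing argument of [O].

### 1.5 Plan of the paper

Section 2 proves the classification. Section 3 constructs stable envelopes over TMF, checks Definition 1 for them, and deduces the criterion by height.

## 2 Stable envelopes and cubic curves

### 2.1 The classification

**2.1.1.** Let $X=T^*\mathbb P^{n-1}$ with $n\ge4$, and let $A=(\mathbb C^\times)^n$. Put
$$\mathcal O=\Bbbk[[\hbar]],\quad K=\operatorname{Frac}\mathcal O,\quad\Lambda=\mathcal O[[a_1,\dots,a_n]],\quad u_{ij}=a_i\ominus a_j .$$
Then $H=h_T(X)=\Lambda[\xi]/\prod(\xi-a_i)$, and restriction to $p_i$ sets $\xi=a_i$.

A chamber is an ordering of the indices. The class $\operatorname{Stab}(p_j)$ vanishes at the points that follow $j$, and
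$$\operatorname{Stab}(p_j)|_{p_j}\doteq\prod_{i\text{ before }j}(\hbar\ominus u_{ij})\prod_{l\text{ after }j}(a_j-a_l).\tag{1}$$
A wall exchanges two neighbors $i,j$. Its only fixed component of positive dimension is the $T^*\mathbb P^1$ through $p_i$ and $p_j$.

**2.1.2.** A *marked cubic* is a Weierstrass cubic $C$ over $\mathcal O$, possibly singular, with an isomorphism of formal groups $\phi:\mathsf F\to\widehat C$ and a section $o$ disjoint from the origin. We may write it as
$$y^2+A_1xy+A_3y=x^3+A_2x^2+A_4x,\qquad o=(0,0).\tag{2}$$
If $u_1\oplus u_2\oplus u_3=0$, the three points $\phi(u_r)$ lie on a line $L(x,y)=0$. Set
$$t_C(u_1,u_2,u_3)=\frac{L(o)}{L(\phi(\hbar))}.\tag{3}$$

**Theorem 1.** *Assume $\hbar\oplus\hbar\ne0$. Equivalence classes of stable envelopes for $T^*\mathbb P^{n-1}$, $n\ge4$, are in bijection with isomorphism classes of marked cubics.*

The assumption excludes only infinite height in characteristic 2. The bijection matches $t_C$ with the invariant $t$ of Lemma 2.4.

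**2.1.3. Example.** A smooth $C$ gives the elliptic envelopes of [AO, FRV], with Kähler parameter $o$. A cuspidal cubic marked at its cusp gives the envelopes of [MO]. A nodal cubic marked at its node gives the K-theoretic ones.

### 2.2 A matrix and its minors

**2.2.1.** Fix a system of stable envelopes. By locality and (1), the class $\operatorname{Stab}(p_j)$ depends, up to a unit, only on the set $S$ of indices that precede $j$. Call it $s_{j,S}$. The classes
$$\delta_j=\prod_{l\ne j}(\xi-a_l)\doteq s_{j,\varnothing}$$
form a basis of $H\otimes\operatorname{Frac}\Lambda$, and $s_{j,S}$ is a combination of the $\delta_l$ with $l\in S\cup\{j\}$.

For orderings that begin with $i$, the span of the classes $\operatorname{Stab}(p_j)$, $j\ne i$, is independent of the ordering, again by locality. Let $\beta_i$ be the functional that kills this span and has $\beta_i(\delta_i)=1$. Then $\beta_i(s_{j,S})=0$ for $i\in S$. Define
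$$M_{ij}=\beta_i(\delta_j).$$
An equivalence conjugates $M$ by a diagonal matrix.

**Lemma 2.1.** *For $i\ne j$ we have $M_{ij}=\hbar\mu_{ij}/(\hbar\ominus u_{ij})$ with $\mu_{ij}\in\Lambda^\times$. The columns $j$ and $l$ of $M$ agree when $a_j=a_l$.*

*Proof.* Write $s_{j,\{i\}}=\psi(\xi)\prod_{l\ne i,j}(\xi-a_l)$ with $\psi$ linear. This class is proportional to $\psi(a_j)\delta_j-\psi(a_i)\delta_i$, so $M_{ij}=\psi(a_i)/\psi(a_j)$. By normalization, $\psi(a_j)\doteq\hbar\ominus u_{ij}$ and $\hbar$ divides $\psi(a_i)$. Hence $\mu_{ij}\in\Lambda$. It equals 1 at $a_i=a_j$, so it is a unit.

By (1), the restriction matrix of the envelopes has determinant equal, up to a unit, to the Vandermonde times factors $\hbar\ominus u_{ij}$. So they form a basis of $H$ once these factors are inverted, and $\beta_i(H)$ has no other denominators. Since $\delta_j-\delta_l\in(a_j-a_l)H$, the second claim follows. ∎

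In particular, the entries of $M$ lie in $K[[a_1,\dots,a_n]]$.

**2.2.2.** Let $\tau_S$ be the principal minors of $M$. They are nonzero because $M\equiv1$ modulo $\hbar$. Writing $Si$ for $S\cup\{i\}$, put
$$f^S_{ij}=\frac{\tau_S\,\tau_{Sij}}{\tau_{Si}\,\tau_{Sj}}.$$

**Lemma 2.2.** *We have $f^S_{ij}\in\operatorname{Frac}\mathcal O[[u_{ij}]]$ and $f^{Sl}_{ij}/f^S_{ij}\in K$.*

*Proof.* Scale $s_{j,S}$ so that its $\delta_j$-coefficient is 1. Then $M^S_{ij}=\beta_i(s_{j,S})$ is the Schur complement of the block $S$, and
$$s_{j,Si}=s_{j,S}-\frac{M^S_{ij}}{M^S_{ii}}\,s_{i,S}.$$
Therefore the cross-ratio of the four coplanar vectors $s_{i,S},s_{j,S},s_{j,Si},s_{i,Sj}$ is
$$\frac{M^S_{ij}M^S_{ji}}{M^S_{ii}M^S_{jj}}=1-f^S_{ij}.$$
It is unchanged by rescaling, so locality gives the first claim. The ratio $f^{Sl}_{ij}/f^S_{ij}$ is symmetric in $i,j,l$. It is thus a function of $u_{ij}$ alone and also of $u_{il}$ alone, hence a constant. ∎

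**2.2.3.** Put $g_{ij}=M_{ij}M_{ji}$ and $f_{ij}=1-g_{ij}$. Fix $l$ and let $D_{ij}=M_{ij}-M_{il}M_{lj}$. Lemma 2.2 gives a constant $c\ne0$ with $\tau_{ijl}=cf_{ij}f_{il}f_{jl}$, that is,
$$D_{ij}D_{ji}=f_{il}f_{jl}(1-cf_{ij}).\tag{4}$$

**Lemma 2.3.** *The function $f_{il}$ vanishes to second order at $a_l=a_i$, and the rows $i$ and $l$ of $M$ agree there.*

*Proof.* By Lemma 2.1, $D_{ji}$ vanishes at $a_l=a_i$.

Multiply (4) by $\hbar\ominus u_{ij}$, restrict to the divisor $u_{ij}=\hbar$, and compare orders along $u_{il}=0$. The left side becomes $\hbar\mu_{ij}D_{ji}$. It has order at least 1, because the denominators of $D_{ji}$ specialize to $\hbar$ and $\hbar\oplus\hbar$. On the right, the last factor contributes a nonzero constant, and $f_{jl}$ has a simple pole because $\hbar\oplus u_{jl}=u_{il}$. So $f_{il}$ has order at least 2.

Now return to (4). The derivative $\partial D_{ji}/\partial a_l$ at $a_l=a_i$ is nonzero: the term from $\partial M_{jl}$ has a double pole along $\hbar\ominus u_{ji}=0$, while the other term has at most a simple pole. Since the right side of (4) has a double zero at $a_l=a_i$, the factor $D_{ij}$ also vanishes there. This says $M_{ij}=M_{lj}$. ∎

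Changing one index at a time, we see that $g_{ij}=g(u_{ij})$ for a single series $g$, with $g(\ominus u)=g(u)$. We have
$$g=\frac{\hbar^2G}{(\hbar\ominus u)(\hbar\oplus u)},\qquad f=1-g=\frac{\Phi}{(\hbar\ominus u)(\hbar\oplus u)},\tag{5}$$
where $G\in\mathcal O[[u]]^\times$. The series $\Phi$ is divisible by $u^2$ and congruent to $u\cdot(\ominus u)$ modulo $\hbar$. Hence $\Phi\doteq u^2$.

**2.2.4.** From now on $u_1\oplus u_2\oplus u_3=0$. A subscript $r\in\{1,2,3\}$ on a function of $u$ means evaluation at $u_r$. A prime means the substitution $u\mapsto\ominus u$ in all the variables $u_r$.

**Lemma 2.4.** *There is a symmetric series $t(u_1,u_2,u_3)$ such that*
$$M_{ij}M_{jl}M_{li}=t(u_{ij},u_{jl},u_{li})$$
*for all distinct $i,j,l$. The product in the opposite cyclic order is $t'$, the constant $c$ is independent of the indices, and $t(u,0,\ominus u)=g(u)$.*

*Proof.* The two cyclic products have
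$$\text{product }\ g_1g_2g_3,\qquad\text{sum }\ cf_1f_2f_3-1+g_1+g_2+g_3 .\tag{6}$$
So they are the roots of a monic quadratic over $K[[u_1,u_2]]$. Setting the remaining coordinates to zero gives another factorization of this quadratic. Hence both roots lie in $K[[u_1,u_2]]$.

The agreement of rows and columns gives the value at $u_2=0$. Since $n\ge4$, it also allows us to change one index at a time, so $t$ and $c$ do not depend on the indices. Finally, (6) is invariant under permutations and under the prime, and $t$ is distinguished from the other root by having its poles along $\hbar\ominus u_r=0$. ∎

### 2.3 The cubic

**2.3.1.** Define $\rho$, $P$ and $Y$ by
$$t(u,\epsilon,\ominus u\ominus\epsilon)=g(u)+\epsilon\rho(u)+O(\epsilon^2),\qquad P=\frac1f,\qquad Y=\frac{\rho}{f^2}.$$

**Proposition 2.5.** *The three points $(P_r,Y_r)$ are collinear, and $(P,Y)$ satisfies a Weierstrass equation over $K$.*

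The proof occupies the next three paragraphs.

**2.3.2.** Take four indices $i,j,m,l$, and let $(u_1,u_2,u_3)=(u_{ij},u_{jm},u_{mi})$. Consider the normalized cyclic product in the Schur complement at $l$,
$$t^\sharp=\frac{D_{ij}D_{jm}D_{mi}}{f_{il}f_{jl}f_{ml}},$$
and the opposite product $t^\flat$. By Lemma 2.2 with $S=\{l\}$, the analog of (6) is
$$t^\sharp t^\flat=\prod(1-cf_r),\qquad t^\sharp+t^\flat=c^\sharp f_1f_2f_3+2-c\sum f_r,\tag{7}$$
with $c^\sharp\in K$. The ring $K[[a_1,\dots,a_n]]$ is integrally closed, so it contains $t^\sharp$ and $t^\flat$. As in Lemma 2.4, they are independent of $a_l$.

Use $M_{ji}D_{ij}=g(u_{ji})-t(u_{ji},u_{il},u_{lj})$ and let $a_l$ tend to $a_m$. Two factors in the numerator vanish and cancel the double zero of $f_{ml}$. We obtain
$$t^\sharp t'=\gamma_0\,(g_1-t')\,f_2Y_2'\,f_3Y_3',\qquad\gamma_0\in K^\times.\tag{8}$$
In particular $Y\ne0$. Letting $a_l$ tend to $a_i$ or $a_j$ gives the cyclic permutations of (8), and reversing the cycle gives $t^\flat=(t^\sharp)'$. Therefore
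$$N=\frac{g_r-t}{f_rY_r}$$
is independent of $r$. Equivalently,
$$Y_r=\ell(P_r),\qquad\ell(s)=\frac{(1-t)s-1}{N}.$$
This proves collinearity. Note that
$$t=\ell(1)/\ell(0).\tag{9}$$

**2.3.3.** By (4), $(g_1-t)(g_1-t')=g_1f_2f_3(1-cf_1)$, and likewise cyclically. It follows that
$$\frac{Y_rY_r'}{P_r(P_r-1)(P_r-c)}=\frac{f_1f_2f_3}{NN'}$$
for every $r$. So this ratio is a constant $\kappa\ne0$:
$$YY'=\kappa P(P-1)(P-c).\tag{10}$$
In particular, $Y$ has a pole of order exactly 3. Comparing roots and leading coefficients, we get
$$\kappa s(s-1)(s-c)-\ell(s)\ell'(s)=\kappa\prod(s-P_r).\tag{11}$$

**2.3.4.** It remains to prove that $Y+Y'$ is an affine function of $P$. Let $\Pi_2,\Pi_3$ be the second and third elementary symmetric functions of the $P_r$. Evaluating (11) at $0$ and $c$, and taking its resultant with $\ell'$, gives
$$\ell(0)\ell'(0)=\kappa\Pi_3,\qquad\ell(c)\ell'(c)=\kappa\prod(P_r-c),\qquad\prod Y'_r=\ell'(0)\ell'(1)\ell'(c).$$
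Since $N'/t'=-1/\ell'(1)$, formula (8) becomes
$$t^\sharp=\gamma\,\frac{\ell'(c)}{\ell(0)},\qquad t^\flat=\gamma\,\frac{\ell(c)}{\ell'(0)},\qquad\gamma\in K.$$
The first equation in (7) gives $\gamma^2=1$. The second equation in (7), and the two lowest coefficients of (11), give respectively
$$\gamma\big(\ell(c)\ell(0)+\ell'(c)\ell'(0)\big)=\kappa(c^\sharp+2\Pi_3-c\Pi_2),$$
$$\ell(c)\ell'(0)+\ell'(c)\ell(0)=\kappa(c^2+2\Pi_3-c\Pi_2).$$
Put $\nu(s)=\ell(s)-\gamma\ell'(s)=\nu_1s+\nu_0$. Subtracting the two equations shows that $\nu(0)\nu(c)\in K$. We also have
$$\nu(P_r)=Y_r-\gamma Y_r',\qquad\nu(c)=cf_1\,\nu(P_1)+(1-cf_1)\nu_0 .$$
Thus $\nu_0$ satisfies a quadratic equation over $K((u_1))$. This field is algebraically closed in $K((u_1))((u_2))$, so $\nu_0$ is independent of $u_2$. By symmetry it is constant. Then $\nu_1=f_r(\nu(P_r)-\nu_0)$ is constant too.

So $Y-\gamma Y'=\nu_1P+\nu_0$. The triple poles must cancel, which forces $\gamma=-1$. With (10), we conclude that
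$$Y^2-(\nu_1P+\nu_0)Y+\kappa P(P-1)(P-c)=0.\tag{12}$$
This proves Proposition 2.5. ∎

**2.3.5. Proposition 2.6.** *We have $t=t_C$ for a marked cubic $C$, unique up to isomorphism.*

*Proof.* We first find a model of (12) over $\mathcal O$. In the notation of (5), put $x=G/\Phi\doteq u^{-2}$, so that $P=1+\hbar^2x$.

By Lemma 2.1, $t$ is a unit times $\hbar^3/\prod(\hbar\ominus u_r)$. Its logarithmic derivative gives
$$\frac\rho g\in\frac1\hbar-\frac1{\hbar\oplus u}+\mathcal O[[u]].$$
Hence $B=\hbar(\hbar\oplus u)\rho/g$ lies in $\mathcal O[[u]]$ and is congruent to $u$ modulo $\hbar$. Moreover,
$$Y/\hbar=x\,(\hbar\ominus u)\,B/\Phi .$$
Since $Y$ has only a triple pole, $B\doteq u$. Also $Y/\hbar\equiv x$ modulo $\hbar$. Therefore
$$y=(Y/\hbar-x)/\hbar\in u^{-3}\mathcal O[[u]]^\times.$$

Rescale $x$ and $y$ to have leading coefficient 1. The point $x=y=0$ is $(P,Y)=(1,0)$, which lies on (12). So (12) takes the form (2), and comparing poles successively shows that $A_i\in\mathcal O$.

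Since $x/y$ is a coordinate, $\phi=(x,y)$ is an isomorphism of formal schemes onto $\widehat C$. It takes triples with sum zero to collinear triples, so it is an isomorphism of formal groups. Both $P$ and $Y$ vanish at $u=\hbar$. Thus (9) is precisely (3).

For uniqueness, start from any marked cubic. Let $P=1-x/x(\phi(\hbar))$, and let $Y=0$ be the line through $o$ and $\phi(\hbar)$. Then (3) gives $t_C(u,0,\ominus u)=1-1/P$, and shows that $Y_r$ is proportional to $(1-t_C)P_r-1$. So $t_C$ determines the flag $Kx\subset Kx+Ky$ in $K((u))$. Intersecting it with $\mathcal O((u))$ recovers $x$ and $y$ up to a change of Weierstrass coordinates fixing $o$. ∎

### 2.4 Proof of Theorem 1

**2.4.1.** We check that $t$ determines the envelopes. Suppose $M$ and $\widetilde M$ have the same $t$, hence the same $g$. Then
$$\widetilde M_{ij}=M_{ij}\,d_j/d_i,\qquad d_j=\widetilde M_{1j}/M_{1j}\in\Lambda^\times.$$
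By Lemma 2.1, $d_j\equiv d_l$ modulo $a_j-a_l$. Lagrange interpolation therefore gives a unit $d\in H$ with restrictions $d_j$, and $\widetilde\beta_i$ is proportional to $\beta_i\circ d$.

Since $\tau_S\ne0$, the class $s_{j,S}$ is determined up to a scalar by its support and the equations $\beta_i=0$, $i\in S$. Together with (1), this gives $\widetilde s_{j,S}\doteq d^{-1}s_{j,S}$.

**2.4.2.** It remains to construct envelopes with $t=t_C$. We treat the universal cubic (2) over $\Bbbk=\mathbb Z[A_1,\dots,A_4]$, with $\phi$ the identity. The general case follows by specialization, because the R-matrices below have only $u$ and $\hbar\ominus u$ as denominators.

Write $[v]$ for the divisor of the section $\phi(v)$, and put $b_i=a_i\ominus\hbar$. The smooth locus of $C$ acts on $C$, so the section $o^*=\phi(\hbar)-o$ is defined. Let
$$\mathcal N=\mathcal I_{o^*}([0]).$$
This sheaf is flat over $\Lambda$. On each closed fiber it has Euler characteristic zero and no sections.

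Let $D$ be a combination of the $[a_i]$ and $[b_i]$ of degree zero. It vanishes on closed fibers, so $R\Gamma(\mathcal N(D))=0$. Hence, for an effective combination $E$,
$$H^0(\mathcal N(D+E))\xrightarrow{\ \sim\ }H^0(\mathcal N(D+E)|_E).\tag{13}$$
In particular, $r\mapsto\xi\prod(\xi-a_i)\,r(\xi)$ identifies $H^0(\mathcal N(\sum[a_i]))$ with $H$.

**2.4.3.** Let $r_{j,S}$ generate the free rank one module
$$H^0\Big(\mathcal N\big([a_j]+\textstyle\sum_{i\in S}([a_i]-[b_i])\big)\Big).$$
By (13), its class in $H$ is
$$s_{j,S}=\text{unit}\cdot\prod_{i\in S}(\xi-b_i)\prod_{l\notin Sj}(\xi-a_l).$$
Support and normalization follow.

The four functions attached to a wall $(i,j;S)$ lie in a module of rank two, again by (13). So the transition matrix is a single $2\times2$ block. Restricting to $p_i$ and $p_j$ shows that three of its entries are, up to units,
$$\frac{\hbar}{\hbar\ominus u},\qquad\frac{u}{\hbar\ominus u},\qquad\frac{\hbar}{\hbar\ominus u},\qquad u=u_{ij}.$$
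These three units can be removed by rescaling. Locality then holds provided the cross-ratio of the four classes depends only on $u$.

**2.4.4.** This property and the equality $t=t_C$ are identities over $\mathbb Z[A_i]$. We may check them for smooth complex curves. In the uniformizing coordinate $w$, with $\sigma$ the Weierstrass function,
$$r_{j,S}\propto\frac{\sigma(w+o-\hbar)\,\sigma\big(w-a_j-o-(|S|-1)\hbar\big)}{\sigma(w)\,\sigma(w-a_j)}\prod_{i\in S}\frac{\sigma(w-b_i)}{\sigma(w-a_i)} .$$
The functional $\beta_i$ is proportional to evaluation at $b_i$. So, up to scaling rows and columns,
$$M^S_{ij}=\frac{\sigma(o+|S|\hbar-u_{ij})}{\sigma(\hbar-u_{ij})}.$$
The cross-ratios depend only on $u_{ij}$, and $o\mapsto o+|S|\hbar$ is the dynamical shift. The line in (3) is $L\propto\prod\sigma(w-u_r)/\sigma(w)^3$, which gives $t=t_C$. This proves Theorem 1. ∎

## 3 Stable envelopes over TMF

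### 3.1 Spectral elliptic cohomology

**3.1.1.** Let $\mathsf E$ be the universal oriented spectral elliptic curve over an affine étale chart of the moduli stack. The limit of the rings of functions on these charts is TMF [L]. For a torus $T$, put $\mathcal E_T=\operatorname{cochar}(T)\otimes\mathsf E$. In topological statements we replace tori by their compact forms.

We use the following result of [GM], see also [LMN, Theorem A]. There is an exact symmetric monoidal contravariant functor $\operatorname{Ell}_T$ from finite $T$-spectra to $\operatorname{QCoh}(\mathcal E_T)$, natural in $T$ and in the chart. For a virtual representation $W=\sum\pm w$, the sheaf $\Theta(W)=\operatorname{Ell}_T(S^{-W})$ is invertible, and $\pi_0\Theta(W)=\bigotimes w^*\mathcal O([0])^{\pm1}$.

**3.1.2.** In Sections 3.1 and 3.2 we take the setting of [O]. Thus $X$ is any smooth quasi-projective $T$-variety, $A\subset T$ is a subtorus with a chosen chamber, and the union of the attracting manifolds is closed. Fixed points need not be isolated.

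Let $V_0$ be a virtual bundle that is *attractive*: on each component of $X^A$, the $A$-weights of $V_0-N_{<0}$ satisfy $\sum\pm w^2=0$. Choose an ample equivariant line bundle $\mathcal L$. Enlarge $T$ by a factor $\mathbb C_z^\times$ acting trivially, and set
$$V=V_0+(z-1)(\mathcal L-1),\qquad V_F=V|_F-N_{<0}\quad\text{for }F\subset X^A .$$

**3.1.3.** For a closed union $Z$ of attracting manifolds, let $\mathcal H_Z$ be $\operatorname{Ell}_T$ of the Thom spectrum of $-V$ over the pair $(X,X\setminus Z)$. Let $\mathcal H(F)=\operatorname{Ell}_T(F^{-V_F})$.

By the tubular neighborhood theorem and homotopy invariance, $\mathcal H_Z$ has a finite filtration whose graded pieces are the $\mathcal H(F)$, for the fixed components $F\subset Z$.

### 3.2 Existence and uniqueness

**3.2.1.** Let $\pi:\mathcal E_T\to\mathcal E_{T/A}$ be the projection. We say that a statement holds *away from resonances* if it holds over the complement of a closed subset of $\mathcal E_{T/A}$ that meets every translate of $\mathsf E_z$ in a finite set.

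**Lemma 3.1.** *Let $F,F'\subset X^A$ be smooth connected invariant subvarieties on which $\mathcal L$ has different $A$-weights $\lambda,\lambda'$. Then $\pi_*\mathcal Hom(\mathcal H(F),\mathcal H(F'))=0$ away from resonances.*

*Proof.* Up to homotopy, $F$ has finitely many equivariant cells $T/\Gamma$, with $\Gamma\supset A$. Every representation of $\Gamma$ extends to $T$. So $\mathcal H(F)$ is a finite extension of sheaves $\Theta(W)\otimes\pi^*\mathcal G$, where $\mathcal G$ is dualizable and $W$ extends a fiber of $V_F$. We choose $W$ by extending the fibers of $V_0-N_{<0}$ and of $\mathcal L$ separately. By the projection formula, it suffices to treat $\pi_*\Theta(W'-W)$.

By attractivity, $\pi_0\Theta(W'-W)$ is algebraically trivial on the fibers of $\pi$. Translation by $z$ changes its class in the dual abelian variety by $\pm(\lambda'-\lambda)\otimes z$. So it is nontrivial on the fibers away from resonances, and then it has no cohomology. The descent spectral sequence gives the claim. ∎

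**3.2.2. Theorem 2.** *Let $F$ be a fixed component and $Z=\bigcup_{F'\le F}\operatorname{Attr}(F')$. Away from resonances, the restriction $\mathcal H_Z\to\mathcal H(F)$ has a contractible space of sections $\operatorname{Stab}$. These sections descend to the moduli stack of oriented elliptic curves. The same holds if $Z$ is enlarged by attracting manifolds of components of lower $\mathcal L$-weight, as long as it stays closed.*

*Proof.* The fiber of the restriction is filtered by the other $\mathcal H(F')$. Their $\mathcal L$-weights differ from that of $F$, by ampleness [O, §2.3]. By Lemma 3.1, the spectrum of maps from $\mathcal H(F)$ to this fiber is zero. So the space of sections is contractible.

The resonances and the vanishing are compatible with changes of chart. The space of sections over the stack is therefore a limit of contractible spaces. ∎

### 3.3 Verification of the axioms

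**3.3.1.** Return to the assumptions of Section 1.2. Suppose $X$ has a *polarization*, that is, $TX=T^{1/2}+\hbar\,(T^{1/2})^\vee$ in $K_T(X)$. Then $V_0=T^{1/2}$ is attractive for every chamber of every subtorus of $A$.

**Proposition 3.2.** *Let $E$ be an elliptic curve over an algebraically closed field, let $\Bbbk$ be its function field, and let $\mathsf F=\widehat E$. Then every polarized $X$ has stable envelopes over $\Bbbk$ in the sense of Definition 1.*

**3.3.2.** All the cells are even, so the sheaves above have locally free $\pi_0$. Complete them along the origin in the variables of $A$ and $\hbar$, specialize to $E$, and take $z$ to be the generic point of $E$. This point is not resonant.

Then $\operatorname{Ell}_T(X^{-V})$ becomes a free rank one module over the local ring $h_T(X)$, and $\mathcal H(p)$ becomes one over $h_T(\mathrm{pt})$. Choosing generators turns Theorem 2 into classes $\operatorname{Stab}_{\mathfrak C}(p)$. Their support and diagonal restrictions are correct by construction.

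**3.3.3.** At $\hbar=0$ we use the deformation argument of [MO, §3.7]. The variety $X$ is the central fiber of a smooth $A$-equivariant family over $\mathbb C$ whose other fibers are affine. The bundle $\mathcal L$ extends to an ample bundle, and the inclusion of $X$ is an equivariant homotopy equivalence, see also [BPW].

Let $Z$ be the union of $\operatorname{Attr}(p)$ and the attracting manifolds of lower $\mathcal L$-weight. Restriction from the family to any fiber is an equivalence on $\mathcal H_Z$, since it is one on the graded pieces. In an affine fiber $\operatorname{Attr}(p)$ is closed, so it gives a section that vanishes at all other fixed points. Transport this section to $X$. By uniqueness, it is $\operatorname{Stab}(p)$ at $\hbar=0$. This proves normalization.

**3.3.4.** Let $\mathfrak C'$ be a wall of $\mathfrak C$, let $A'=\ker\alpha$, and let $F$ be the component of $X^{A'}$ through $p$. Take $Z$ as in Theorem 2 for $A'$ and $F$. That theorem splits
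$$\mathcal H_Z=\mathcal H(F)\oplus\mathcal H_{Z\setminus\operatorname{Attr}(F)} .$$
The class $\operatorname{Stab}_{\mathfrak C}(p)$ is supported in $Z$. Its second component is zero by Lemma 3.1 for $A'$. Its first component is the stable envelope of $p$ in $F$, by uniqueness. This is the triangle lemma,
$$\operatorname{Stab}_{\mathfrak C}=\operatorname{Stab}_{\mathfrak C'}\circ\operatorname{Stab}_{\mathfrak C/\mathfrak C'} .$$
So the transition matrix across the wall is that of $F$ with the twist $V_F$.

**3.3.5.** Let $T_0^{1/2}$ and $W$ be the $A'$-fixed and attracting parts of $T^{1/2}|_F$. Then
$$V_F=T^{1/2}_0+W-\hbar W^\vee+(z-1)(\mathcal L-1).$$
On $\pi_0$, Thom sheaves are invariant under duality. They are also trivial on products of three classes of rank zero, by the theorem of the cube [O, Lemma A.1].

So we may replace $W-\hbar W^\vee$ by $(1-\hbar^{-1})W$, and then remove the $A'$-characters from $W$ and $\mathcal L$. This changes the Thom sheaf only by a line bundle pulled back from $\mathcal E_T$, which does not affect transition matrices.

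The new twist is $T/A'$-equivariant and attractive. Uniqueness also holds on $\pi_0$, by the same vanishing, so the envelopes of $F$ are pulled back from $T/A'$. Their transition matrix depends only on $e(\alpha)$, $\hbar$ and $z$. Its denominators are Euler classes of nontrivial characters, which are nonzero over $\Bbbk$. This proves locality and Proposition 3.2. ∎

### 3.4 Heights

**Theorem 3.** *Let $\mathsf F$ be a formal group law of finite height over a field of positive characteristic. The following are equivalent.*

1. *The height of $\mathsf F$ is 1 or 2.*
2. *Over some field extension, every polarized $X$ as in Section 1.2 has stable envelopes.*
3. *Over some field extension, $T^*\mathbb P^3$ has stable envelopes.*

*Moreover, $T^*\mathbb P^3$ has no stable envelopes over any domain with a residue field over which the formal group has finite height at least 3.*

*Proof.* By Lazard's theorem, formal groups over an algebraically closed field are classified by height. Heights 1 and 2 are realized by ordinary and supersingular elliptic curves. So Proposition 3.2 gives $1\Rightarrow2$, and $2\Rightarrow3$ is clear.

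Suppose $T^*\mathbb P^3$ has stable envelopes over a domain $\Bbbk$ with a point of finite height. Then $\hbar\oplus\hbar\ne0$, and Theorem 1 applies. Setting $\hbar=0$ shows that $\mathsf F$ is the formal group of a Weierstrass cubic over $\Bbbk$. In positive characteristic, such a group has height 1, 2 or $\infty$. This proves $3\Rightarrow1$ and the last claim. ∎

**Corollary 3.3.** *There are no stable envelopes for $T^*\mathbb P^3$ in $MU$ or $BP$, nor in $BP\langle m\rangle$, Morava $E_m$ or Morava $K(m)$ for $m\ge3$. This remains true after any faithfully flat extension of the coefficients to a larger domain.*
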